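\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}[1]{\medskip\noindent{\it Proof of #1:} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title[Small CMC hypersurfaces]{Concentration of CMC hypersurfaces of arbitrary topology and area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed embedded hypersurface with constant mean curvature and diameter $\delta$ in a compact Riemannian manifold lies in the region where $|\nabla\Scal|\le C\delta$. Nothing is assumed about its topology or its area. This answers a question of Pacard and Xu for embedded hypersurfaces. We also prove that, near a nondegenerate local maximum of the scalar curvature, the only connected ones are the spheres of Ye.
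\end{abstract}

\maketitle

\section*{Introduction}

Let $(M,g)$ be a smooth compact Riemannian manifold without boundary, of dimension $m=n+1\ge3$. This article is about the position and the shape of closed hypersurfaces of $M$ with constant mean curvature (CMC) and small diameter. The mean curvature $H$ is the sum of the principal curvatures.

Examples are obtained by perturbing small geodesic spheres. Ye \cite{Ye} showed that a punctured neighbourhood of a nondegenerate critical point of the scalar curvature is foliated by CMC spheres, and Pacard and Xu \cite{PX} obtained CMC spheres without nondegeneracy. Several spheres can also be joined by small necks. Malchiodi and Pacard did this with two spheres (see \cite{Pa}), and Butscher and Mazzeo \cite{BM} with chains whose number of spheres grows like $H$. The role of the scalar curvature in these constructions leads to the following question of \cite{PX}, which we take in the form recorded in \cite{La}.

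\medskip
\noindent{\it If every ball centred at $p$ contains a closed CMC hypersurface, must $p$ be a critical point of the scalar curvature?}
\medskip

Positive answers are known for the leaves of a regular foliation (Ye \cite{Ye}), for boundaries of isoperimetric domains (Druet \cite{Dr}) and for curves in surfaces (Sun \cite{Su}). To our knowledge the most general result is that of Laurain \cite{La}. It gives a positive answer when $m=3$ and the surfaces are embedded spheres of area $O(H^{-2})$. Its proof is a blow-up analysis of conformal parametrizations, in which the area bound keeps the number of bubbles bounded.

We remove the assumptions on the dimension, the topology and the area, and we weaken embeddedness. A CMC hypersurface $\Sigma$ is called {\it Alexandrov embedded} if it is the boundary of a compact connected $m$-manifold $\Omega$ immersed in $M$, and $H>0$ for the outward normal. A closed connected embedded CMC hypersurface of small diameter is of this kind. The diameter is always measured in $M$.

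\begin{thm}\label{main}
There exist $\delta_0>0$ and $C>0$, depending only on $(M,g)$, such that every Alexandrov embedded CMC hypersurface $\Sigma$ of diameter $\delta\le\delta_0$ satisfies
\[
\sup_\Sigma|\nabla\Scal|\le C\delta\qquad\text{and}\qquad|\nabla\Scal(p_\Sigma)|\le C\delta^2,
\]
where $p_\Sigma$ is the Riemannian centre of mass of $\Sigma$.
\end{thm}

In other words, a point where $\nabla\Scal\ne0$ has a neighbourhood containing no closed embedded CMC hypersurface at all. So the answer to the question is yes for embedded hypersurfaces.

The order of the first estimate is optimal, as Ye's spheres show. The smallness of the diameter cannot be replaced by $H\to+\infty$, since the CMC tubes of Mazzeo and Pacard \cite{MP} condense on any nondegenerate closed geodesic.

Near a maximum of the scalar curvature, the same method gives a complete classification.

\begin{thm}\label{rigid}
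Let $p$ be a nondegenerate local maximum of the scalar curvature. There exists $\delta_1>0$ such that every closed connected embedded CMC hypersurface contained in $B(p,\delta_1)$ is a leaf of Ye's foliation around $p$.
\end{thm}

This is a local form of Alexandrov's theorem which needs no symmetry of the metric. The closest earlier statement is due to Brendle \cite{Br}. He proved that closed embedded CMC hypersurfaces are umbilic in a rotationally symmetric ball, if the warping function is increasing and the scalar curvature is nonincreasing in the radius. The examples of Malchiodi and Pacard show that small CMC hypersurfaces are not single bubbles in general.

We do not settle the question for hypersurfaces which are only immersed. Our proof uses the domain $\Omega$ throughout, and Wente's tori \cite{Wen} show that immersed CMC surfaces need not resemble unions of spheres.

\medskip
Our starting point is the proof of Alexandrov's theorem by Montiel and Ros \cite{MR}, which plays the Heintze--Karcher inequality \cite{HK} against Minkowski's formula. In Euclidean space, the deficit in this inequality was used to prove closeness to unions of balls by Ciraolo and Maggi \cite{CM} and by Julin and Niinikoski \cite{JN}; see also \cite{DM}. We also use Weinberger's $P$-function \cite{Wei}, and balancing formulas in the spirit of \cite{KKS,BM}. The new ingredient is a decomposition into bubbles whose error is {\it linear} in the deficit, with constants independent of the number of bubbles. Both features are needed. After a dilation which makes $H=n$, the scalar curvature exerts on each bubble a force of order $\eps^3$, where $\eps$ is the original radius of the bubble. We show that the deficit is $O(\eps^2\delta)$ per bubble, and the error is tested against a tensor of size $\eps\delta$. The product is negligible compared with $\eps^3$, but this would fail with the square root of the deficit.

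\medskip
The paper is organized as follows. Section \ref{s1} introduces the balancing formula and the bubbles. Section \ref{s2} defines the deficit and relates it to the distance function to $\Sigma$. In section \ref{s3} we decompose $\Sigma$ into bubbles, using a local estimate which is proved in section \ref{s4}. Theorems \ref{main} and \ref{rigid} are proved in sections \ref{s5} and \ref{s6}. The appendices contain the construction of the bubbles and two lemmas on harmonic functions.

\section{The balancing formula and the bubbles}\label{s1}

Throughout the paper, $\Sigma=\partial\Omega$ is an Alexandrov embedded CMC hypersurface whose image lies in a closed ball $\overline B(p,\delta)$ with $\delta\le\delta_0$. Tensors on $M$ are pulled back to $\Omega$, and points of $\Omega$ are identified with their images when no confusion can arise. Constants $C$, $c$ and those implied by $O(\cdot)$ depend only on the original manifold $(M,g)$. We decrease $\delta_0$ whenever necessary.

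At a point of $\Sigma$ farthest from $p$, comparison with a geodesic sphere gives $H\ge n/(2\delta)$. We set
\[
\eps=n/H\le2\delta
\]
and {\bf replace $g$ by $\eps^{-2}g$}. From now on,
\[
H=n,\qquad|\nabla^k\mathrm{Rm}|\le C_k\eps^{2+k},\qquad\Sigma\subset\overline B(p,\delta/\eps).
\]
In normal coordinates on any ball of radius $10$, we have $g_{ij}=\delta_{ij}+O(\eps^2)$ in every $C^k$ norm.

Let $\nu$ be the outward unit normal. For a $2$-tensor $h$, put
\[
T(h)=\int_\Sigma\big(\tr h-h(\nu,\nu)\big)-n\int_\Omega\tr h .
\]
By the first variation formula and the divergence theorem, every vector field $X$ satisfies the {\it balancing formula}
\begin{equation}\label{bal}
T(\nabla X)=\int_\Sigma(H-n)\langle X,\nu\rangle=0 .
\end{equation}

We will compare $\Sigma$ with the approximate solutions of \cite{Ye,PX}. Their construction is recalled in appendix \ref{aA}. We write $\xi$ for a point of the unit sphere $\Sn\subset T_qM$.

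\begin{lemma}\label{ye}
For every $q\in M$ there exist a function $f_q$ on $\Sn$, orthogonal in $L^2$ to the linear functions, and a vector $\ell_q\in T_qM$, such that
\[
S_q=\{\exp_q((1+f_q(\xi))\xi):\xi\in\Sn\}
\]
has mean curvature $n+\langle\ell_q,\xi\rangle$. The pair $(f_q,\ell_q)$ is unique in a fixed neighbourhood of $0$ in $C^{2,1/2}\times T_qM$. Moreover $f_q=O(\eps^2)$ in every $C^k$ norm, and
\[
\ell_q=-\frac{\nabla\Scal(q)}{2(m+2)}+O(\eps^5)=O(\eps^3).
\]
A nondegenerate critical point of $\Scal$ has a neighbourhood in $M$, independent of $\eps$, in which $q\mapsto\ell_q$ has exactly one zero when $\eps$ is small. The corresponding spheres $S_q$ are the leaves of Ye's foliation.
\end{lemma}

We call $S_q$ the {\it bubble} centred at $q$. We define $T_q$ like $T$, with $S_q$ and the domain it bounds in place of $\Sigma$ and $\Omega$.

\begin{lemma}\label{force}
Let $b=|\Sn|/(2m(m+2))$. For every vector field $X$,
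\[
T_q(\nabla X)=-b\,\langle\nabla\Scal,X\rangle(q)+O\Big(\sup_{B(q,2)}\big(\eps^5|X|+\eps^5|\nabla X|+\eps^3|\nabla^2X|\big)\Big).
\]
\end{lemma}

\pf{lemma \ref{force}} As in \eqref{bal}, $T_q(\nabla X)=\int_{S_q}\langle\ell_q,\xi\rangle\langle X,\nu\rangle$. The area element of $S_q$ is $(1+O(\eps^2))\,d\xi$, and
\[
\langle X,\nu\rangle=\langle X(q),\xi\rangle+\langle\nabla_\xi X,\xi\rangle+O\big(\sup(\eps^2|X|+\eps^2|\nabla X|+|\nabla^2X|)\big).
\]
The second term is even in $\xi$, so it does not contribute. The first one gives $\frac{|\Sn|}{m}\langle\ell_q,X(q)\rangle$, and we conclude with lemma \ref{ye}.\epf

\section{Preliminaries}\label{s2}

\subsection*{The deficit}
Let $UM$ be the unit tangent bundle. For $\theta=(x,\nu)\in UM$, let $\gamma_\theta(t)=\exp_x(-t\nu)$, and let $y=y(\theta,t)$ solve
\[
y''+\tfrac1n\Ric(\gamma_\theta',\gamma_\theta')\,y=0,\qquad y(0)=1,\quad y'(0)=-1 .
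\]
Then $y=1-t+O(\eps^2)$ in $C^2(UM\times[0,2])$. So $y'\le-1/2$, and $y$ has a single zero $t_0(\theta)$ in $[0,2]$. We fix
\[
R=1+K\eps^2,
\]
where the constant $K$ is so large that $t_0\le R$ on $UM$. We write $y_+=\max(y,0)$. A point $x$ of a hypersurface is identified with $(x,\nu(x))\in UM$, so that functions on $UM$ can be integrated over $\Sigma$ and over $S_q$.

Let $d$ be the distance to $\Sigma$ in $\Omega$, and let $t_c(x)$ be the cut distance of $x\in\Sigma$. Up to a null set, $\Omega$ is parametrized by $(x,t)\mapsto\gamma_x(t)$ with $0\le t<t_c(x)$. Let $J(x,t)$ be the Jacobian of this map, extended by $0$ for $t\ge t_c(x)$. For $t<t_c$, the function $j=J^{1/n}$ satisfies $j''+\frac1n\Ric(\gamma',\gamma')j\le0$, with $j(0)=1$ and $j'(0)=-1$; see \cite{HK}. Sturm's comparison gives
\begin{equation}\label{hk}
t_c\le t_0,\qquad J\le y_+^n,\qquad\partial_tJ/J\le ny'/y\quad\text{for }t<t_c .
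\end{equation}
In particular $d\le R$. The {\it deficit} of $\Sigma$ is
\[
D=\int_\Sigma\int_0^2(y_+^n-J)\,dt\ge0 .
\]

For a $2$-tensor $h$, define a function on $UM$ by
\[
\Phi_h(x,\nu)=\tr h(x)-h(\nu,\nu)-n\int_0^2\tr h(\gamma_{(x,\nu)}(t))\,y_+^n\,dt .
\]
Let $\|h\|_z$ be the $C^1$ norm of $h$ on $B(z,4)$. For a function $\Phi$ on $UM$, let $\|\Phi\|_z$ be the sum of its supremum and its Lipschitz constant above $B(z,2)$. In both cases, $\|\cdot\|$ is the supremum of $\|\cdot\|_z$ over $z\in\Omega$. The expansion of $y$ gives
\begin{equation}\label{phi}
\|\Phi_h\|_z\le C\|h\|_z,\qquad\|\Phi_g\|\le C\eps^2 .
\end{equation}
Integrating over $\Omega$ along the rays $\gamma_x$, we obtain
\begin{equation}\label{TPhi}
T(h)=\int_\Sigma\Phi_h+O(D\|h\|),\qquad T(g)=\int_\Sigma\Phi_g+nmD .
\end{equation}

\subsection*{The distance function}
We set
\[
s=R-d\ge0,\qquad w=\tfrac12s^2,\qquad a=\tfrac1{100}.
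\]
The function $w$ is Lipschitz, and $|\nabla w|^2=2w$ almost everywhere. For the unit ball of $\R^m$, with $R=1$, it is $\frac12|x|^2$.

Let $\zeta\in T_zM$ with $0<|\zeta|<R$. Let $\Theta(z,\zeta)\in UM$ be the image of $(z,\zeta/|\zeta|)$ by the geodesic flow at time $R-|\zeta|$. If $x\in\Sigma$ and $z=\gamma_x(t)$ with $0<t<t_c(x)$, then
\[
|\nabla w(z)|=R-t,\qquad\Theta(z,\nabla w(z))=(x,\nu(x)).
\]
Evaluating $y$ and $y'$ at $(\Theta(z,\zeta),R-|\zeta|)$, we put, wherever $y>0$,
\[
\varrho(z,\zeta)=-n\,\frac{y+|\zeta|\,y'}{y}.
\]
Since $y+(R-t)y'=O(\eps^2)$ in $C^1$, we have $|\varrho|\le C\eps^2/y$, and
\begin{equation}\label{rholip}
|\varrho(z,\zeta)-\varrho(z,\zeta')|\le C\eps^2|\zeta-\zeta'|\qquad\text{if }|\zeta|,|\zeta'|\in[a/6,6a].
\end{equation}

\begin{lemma}\label{lap}
Let $\rho=\varrho(\cdot,\nabla w)$. In the interior of $\Omega$ we have
\[
\Delta w=m+\rho+\mu,
\]
where $\mu$ is a nonnegative measure with
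\begin{equation}\label{mass}
\mu(\Omega)\le C(D+\eps^6|\Sigma|).
\end{equation}
Moreover, every Lipschitz function $\phi$ with compact support in the interior of $\Omega$ satisfies
\begin{equation}\label{hardy}
\Big|\int_\Omega\rho\,\phi\Big|\le C\eps^2\int_\Omega|\nabla\phi| .
\end{equation}
\end{lemma}

\pf{lemma \ref{lap}} Define $\eta=-ny'/y$ at the point $\gamma_x(t)$, for $t<t_c(x)$. Then $\eta\ge1/y$ and $m+\rho=1+s\eta$. If $\phi\ge0$, we integrate by parts along each ray. The boundary term at $t=t_c$ is nonnegative, so \eqref{hk} gives
\begin{equation}\label{ibp}
\int_\Omega\langle\nabla\phi,\nabla d\rangle=\int_\Sigma\int_0^{t_c}\partial_t\phi\,J\,dt\ge-\int_\Sigma\int_0^{t_c}\phi\,\partial_tJ\,dt\ge\int_\Omega\phi\,\eta .
\end{equation}
Thus $\Delta s-\eta$ is a nonnegative measure. As $\Delta w=1+s\Delta s$, the equation holds with $\mu=s(\Delta s-\eta)$. Since $|\rho|\le C\eps^2\eta$, applying \eqref{ibp} to $|\phi|$ gives \eqref{hardy}.

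Near $\Sigma$ the function $w$ is smooth, and $\partial_\nu w=R$ on $\Sigma$. Hence
\[
\mu(\Omega)=R|\Sigma|-\int_\Omega(m+\rho).
\]
Along a ray, extend $m+\rho=1-n(R-t)y'/y$ to all $t<t_0$. Then $(m+\rho)y^n=-\partial_t((R-t)y^n)$, whose integral over $[0,t_0]$ is $R$. Therefore
\[
\mu(\Omega)=\int_\Sigma\int_0^{t_0}(m+\rho)(y^n-J)\,dt .
\]
Where $y\ge\eps^2$, we have $m+\rho\le C$. The remaining values of $t$ form an interval of length at most $2\eps^2$, on which $(m+\rho)y^n\le C\eps^{2n}$. Since $n\ge2$, this proves \eqref{mass}.\epf

\subsection*{The same quantities for a bubble}
Let $\theta=(x,\nu)\in UM$, and let $A$ be a symmetric endomorphism of $\nu^\perp$. Let $\mathcal R(t)$ be the curvature operator along $\gamma_\theta$ in a parallel frame. Let $Y$ solve $Y''+\mathcal RY=0$ with $Y(0)=I$ and $Y'(0)=-A$. If $A$ is the shape operator of a hypersurface, then $\det Y$ is the Jacobian of its inward normal exponential map.

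Both $\det Y$ and $y^n$ are smooth functions of $(A,\mathcal R)$, and they equal $(1-t)^n$ at $(I,0)$. In their linearizations at this point, the curvature contributes the same term
\[
-(1-t)^{n-1}\int_0^t(t-t')(1-t')\tr\mathcal R(t')\,dt'.
\]
It follows that
\begin{equation}\label{Q}
y^n-\det Y=t(1-t)^{n-1}(\tr A-n)+Q(\theta,A,t),
\end{equation}
where $Q$ vanishes to second order in $(A-I,\mathcal R)$. When $A-I=O(\eps^2)$, both $Q$ and $\partial_tQ$ are $O(\eps^4)$, and the derivative of $Q$ with respect to $(\theta,A)$ is $O(\eps^2)$. We set
\[
\Psi(\theta,A)=\int_0^1Q\,dt,\qquad D_q=\int_{S_q}\Psi=O(\eps^4),
\]
where $\Psi$ is evaluated at the shape operator of $S_q$. We write $J_q=\det Y$ for the Jacobian associated with $S_q$. By \eqref{Q} and lemma \ref{ye},
\begin{equation}\label{Jq}
J_q-y^n=O(\eps^3),\qquad\partial_t(J_q-y^n)=O(\eps^3).
\end{equation}
Finally, inside $S_q$ we set $w_q=\frac12(R-\operatorname{dist}(\cdot,S_q))^2$.

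\begin{lemma}\label{model}
\begin{enumerate}[(i)]
\item Use normal coordinates centred at any point, with $|q|\le1$. On the set $\{a/5\le|x-q|\le5a\}$, we have $w_q(x)=\frac12|x-q|^2+O(\eps^2)$ in $C^2$, as a function of $(x,q)$. On this set,
\[
|\nabla w_q|^2=2w_q,\qquad\Delta w_q=m+\varrho(\cdot,\nabla w_q)+O(\eps^3).
\]
\item We have
\[
T_q(h)=\int_{S_q}\Phi_h+O(\eps^3\|h\|_q),\qquad T_q(g)=\int_{S_q}\Phi_g+nmD_q+O(\eps^5).
\]
\end{enumerate}
\end{lemma}

\pf{lemma \ref{model}} In normal coordinates at $q$, the normal exponential map of $S_q$ is $(\xi,t)\mapsto(1-t)\xi+O(\eps^2)$, with an error which is $O(\eps^2)$ in every $C^k$ norm. So there is a constant $C_1$ such that this map is an embedding for $0\le t\le1-C_1\eps^2$. Its image contains the domain bounded by $S_q$, except for a subset of $B(q,C\eps^2)$.

In the region considered in (i), the distance to $S_q$ is therefore the coordinate $t$. It depends smoothly on $(x,q)$ and on the metric, which is $O(\eps^2)$-close to the Euclidean one. This gives the expansion of $w_q$. The equation follows from $\Delta w_q=1-(R-t)\partial_tJ_q/J_q$ and \eqref{Jq}.

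For $|1-t|\le C\eps^2$, both $y^n$ and $J_q$ are $O(\eps^{2n})$. Hence
\[
T_q(h)-\int_{S_q}\Phi_h=n\int_{S_q}\int_0^1\tr h\,(y^n-J_q)\,dt+O(\eps^{2m}\|h\|_q).
\]
The first formula of (ii) follows from \eqref{Jq}. The second follows from \eqref{Q}, because $\int_{S_q}\langle\ell_q,\xi\rangle=O(\eps^5)$.\epf

\section{Decomposition of $\Sigma$ as a sum of bubbles}\label{s3}

Let $Z=\{s\le2a\}\subset\Omega$. If $z\in Z$, then $d(z)\ge98a$. So the ball $B(z,90a)$ of $\Omega$ is identified with the corresponding ball of $M$. The following estimate is proved in section \ref{s4}.

\begin{prop}\label{local}
There exists $\sigma_0>0$ with the following property. Let $z\in Z$, and assume that
\[
\sigma:=\mu(B(z,40a))+\eps^3\le\sigma_0 .
\]
Then, in normal coordinates at $z$, there is a point $q$ such that
\begin{align}
&\big|s(x)-|x-q|\big|\le a/4\qquad\text{on }B(z,20a),\label{loc1}\\
&\int_{\{a/2\le|x-q|\le5a/2\}}|\nabla w-\nabla w_q|\le C\sigma .\label{loc2}
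\end{align}
\end{prop}

We now deduce the decomposition. To shorten the notation, we write $S_i$, $T_i$, $D_i$ for $S_{q_i}$, $T_{q_i}$, $D_{q_i}$.

\begin{thm}\label{dec}
There exist $N\ge0$ and points $q_1,\dots,q_N\in\Omega$ such that every Lipschitz function $\Phi$ on $UM$ and every $2$-tensor $h$ satisfy
\begin{align}
\Big|\int_\Sigma\Phi-\sum_i\int_{S_i}\Phi\Big|&\le C(D+\eps^6N)\|\Phi\|+C\eps^3\sum_i\|\Phi\|_{q_i},\tag{A}\label{A}\\
\Big|T(h)-\sum_iT_i(h)\Big|&\le C(D+\eps^6N)\|h\|+C\eps^3\sum_i\|h\|_{q_i},\tag{B}\label{B}\\
T(g)-\sum_iT_i(g)&=nm\Big(D-\sum_iD_i\Big)+O(\eps^2D+\eps^5N).\tag{C}\label{C}
\end{align}
If $\Omega$ is embedded in $M$, the mutual distances of the $q_i$ in $M$ are at least $10a$.
\end{thm}

\pf{theorem \ref{dec}} We first transport the integral over $\Sigma$ to $Z$ along the rays. Fix a smooth function $\chi\ge0$ supported in $[a,2a]$, with $\int\chi=1$. Define
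\[
F(z,\zeta)=\chi(|\zeta|)\,\frac{\Phi(\theta)}{y(\theta,R-|\zeta|)^n},\qquad\theta=\Theta(z,\zeta),
\]
with $F=0$ when $|\zeta|\notin[a,2a]$. Then
\begin{equation}\label{tr1}
\int_\Omega F(\cdot,\nabla w)=\int_\Sigma\Phi\int\chi(R-t)\frac J{y^n}\,dt=\int_\Sigma\Phi+O(D\|\Phi\|).
\end{equation}
The same computation for a bubble gives, by \eqref{Jq},
\begin{equation}\label{tr2}
\int F(\cdot,\nabla w_q)=\int_{S_q}\Phi+O(\eps^3\|\Phi\|_q),
\end{equation}
where the first integral is taken over the annulus in \eqref{loc2}.

Choose a maximal family of points $z_j\in Z$ whose mutual distances in $\Omega$ are at least $10a$. The balls $B(z_j,10a)$ cover $Z$. The balls $B(z_j,40a)$ have bounded overlap. Indeed, if the $k$-th one meets the $j$-th one, then $B(z_k,5a)\subset B(z_j,85a)$, and the balls $B(z_k,5a)$ are disjoint and almost Euclidean.

Call $j$ {\it good} if proposition \ref{local} applies at $z_j$, and {\it bad} otherwise. We may assume $\eps^3\le\sigma_0/2$, so there are at most $C\mu(\Omega)$ bad indices. The balls $B(z_j,10a)$ with $j$ bad therefore contribute $O(\mu(\Omega)\|\Phi\|)$ to the left-hand side of \eqref{tr1}.

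Number the good indices from $1$ to $N$, and let $q_j$ be the point given by proposition \ref{local}. By \eqref{loc1},
\[
\operatorname{dist}(q_j,z_j)\le9a/4,\qquad Z\cap B(z_j,20a)\subset B(z_j,5a).
\]
So all the other points $z_k$ are at distance at least $20a$ from $z_j$, and $B(z_j,10a)$ is disjoint from all the other balls $B(z_k,10a)$. This also proves the last assertion of the theorem, since $B(q_j,1/2)\subset\Omega$.

By \eqref{loc1} again, the restriction of $F(\cdot,\nabla w)$ to $B(z_j,10a)$ vanishes outside the annulus in \eqref{loc2}. On this ball, $F$ is Lipschitz in $\zeta$ with constant $C\|\Phi\|_{q_j}$. Thus \eqref{loc2} and \eqref{tr2} give
\[
\Big|\int_{B(z_j,10a)}F(\cdot,\nabla w)-\int_{S_j}\Phi\Big|\le C\big(\mu(B(z_j,40a))+\eps^3\big)\|\Phi\|_{q_j}.
\]
We sum over $j$ and use \eqref{tr1} and \eqref{mass}. This gives \eqref{A} with $D+\eps^6|\Sigma|$ in place of $D+\eps^6N$. Taking $\Phi=1$, we get $|\Sigma|\le C(N+D+\eps^6|\Sigma|)$. Hence $|\Sigma|\le C(N+D)$, and \eqref{A} follows.

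Finally, we apply \eqref{A} to $\Phi_h$ and to $\Phi_g$. Together with \eqref{phi}, \eqref{TPhi} and lemma \ref{model} (ii), this gives \eqref{B} and \eqref{C}.\epf

\section{Strong estimate}\label{s4}

This section is devoted to the proof of proposition \ref{local}. We work in normal coordinates at $z$, and we write $B_t$ for the ball of radius $t$ centred at $0$. The symbols $\partial$, $\partial^2$ and $\Delta_0$ denote the Euclidean gradient, Hessian and Laplacian. We set $\tau=\sigma+\eps^2$. Since $\eps^3\le\sigma\le\sigma_0$, the number $\tau$ is as small as we wish, and
\begin{equation}\label{tau}
\tau^2\le C\sigma .
\end{equation}
We first compare $w$ with a Euclidean paraboloid, and then with a bubble.

\medskip
\noindent{\bf Claim 1:} {\it There is a point $q_0$ such that $\big|s-|x-q_0|\big|\le a/20$ on $B_{20a}$, and such that $v_0=w-\frac12|x-q_0|^2$ satisfies}
\[
\|v_0\|_{W^{1,1}(B_{20a})}\le C\tau,\qquad\|\partial v_0\|^2_{L^2(B_{20a})}\le C\sigma .
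\]

\pf{Claim 1} By lemma \ref{lap}, we have $\Delta_0w=m+\mu+\Xi$ in $B_{40a}$, where
\[
\Xi=\partial_i\big((\delta^{ij}-\sqrt{|g|}\,g^{ij})\partial_jw\big)+m(\sqrt{|g|}-1)+\rho\sqrt{|g|}.
\]
As $\partial w$ is bounded, \eqref{hardy} gives $\|\Xi\|_{H^{-1}}\le C\eps^2$. Lemma \ref{split}, applied to $w-\frac12|x|^2$, gives $w=W+u_1+u_2$ with
\[
\Delta_0W=m,\qquad\|u_1\|_{W^{1,1}}\le C\sigma,\qquad\|u_2\|_{H^1}\le C\eps^2 .
\]
The function $W$ is bounded in $L^1(B_{40a})$, hence in $C^1(B_{35a})$.

Put $P=|\partial W|^2-2W$. We know that $|\partial w|^2-2w=O(\eps^2)$, and both $\partial w$ and $\partial W$ are bounded on $B_{35a}$. Therefore
\begin{equation}\label{P}
\|P\|_{L^1(B_{35a})}\le C\tau .
\end{equation}
On the other hand, $\Delta_0P=2|\partial^2W-I|^2$. We test this identity against a cut-off function. Since $\partial^2W-I$ is harmonic, we obtain $|\partial^2W-I|\le C\sqrt\tau$ on $B_{30a}$.

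Set $q_0=-\partial W(0)$ and $\psi=W-\frac12|x-q_0|^2$. Then $\psi$ is harmonic, $\partial\psi(0)=0$, and $|\partial\psi|\le C\sqrt\tau$ on $B_{30a}$. Since $|\partial w|=s+O(\eps^2)$, it follows that
\[
\big\|s-|x-q_0|\big\|_{L^1(B_{30a})}\le C\sqrt\tau .
\]
Both $s$ and $|x-q_0|$ are $2$-Lipschitz. So they differ by at most $a/20$ on $B_{20a}$ if $\sigma_0$ is small. In particular $|q_0|\le3a$.

We now improve $\sqrt\tau$ to $\tau$. We have
\[
P=2\Lambda+|\partial\psi|^2,\qquad\text{where}\quad\Lambda=(x-q_0)\cdot\partial\psi-\psi
\]
is harmonic. By \eqref{P}, $\|\Lambda\|_{L^1(B_{30a})}\le C\tau$, and so $\|\Lambda\|_{C^2(B_{20a})}\le C\tau$. For a unit vector $e$,
\[
\frac d{dt}\big(t\,\partial^2\psi(q_0+te)\big)=\partial^2\Lambda(q_0+te).
\]
Hence $|\partial^2\psi|\le C\tau$ on $B_{20a}$. Then $|\partial\psi|\le C\tau$, and the definition of $\Lambda$ gives $|\psi|\le C\tau$.

Since $v_0=u_1+u_2+\psi$, this proves the $W^{1,1}$ estimate. For the $L^2$ estimate, we distinguish whether $|\partial u_1|\ge\frac12|\partial v_0|$ or not. As $\partial v_0$ is bounded, we find in both cases
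\[
|\partial v_0|^2\le C\big(|\partial u_1|+|\partial u_2|^2+|\partial\psi|^2\big).
\]
The integral of the right-hand side is at most $C(\sigma+\eps^4+\tau^2)\le C\sigma$.\epf

Consider the annuli
\[
\mathcal A=\{a/4<|x-q_0|<4a\},\qquad\mathcal A'=\{a/3<|x-q_0|<3a\},
\]
and put $v=w-w_{q_0}$ on $\mathcal A$.

\medskip
\noindent{\bf Claim 2:} {\it There is $\beta\in\R^m$ such that $|\beta|\le C\tau$ and}
\[
\|v+\beta\cdot(x-q_0)\|_{W^{1,1}(\mathcal A')}\le C\sigma .
\]

\pf{Claim 2} By Claim 1 and lemma \ref{model} (i),
\begin{equation}\label{v}
\|v\|_{W^{1,1}(\mathcal A)}\le C\tau,\qquad\|\partial v\|^2_{L^2(\mathcal A)}\le C\sigma .
\end{equation}
Subtracting the first order equations satisfied by $w$ and $w_{q_0}$, we get
\[
\langle\nabla w_{q_0},\nabla v\rangle-v=-\tfrac12|\nabla v|^2 .
\]
As $\nabla w_{q_0}=x-q_0+O(\eps^2)$, it follows from \eqref{v} and \eqref{tau} that
\begin{equation}\label{rad}
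\|(x-q_0)\cdot\partial v-v\|_{L^1(\mathcal A)}\le C(\sigma+\eps^2\tau)\le C\sigma .
\end{equation}
Subtracting the second order equations, we get
\[
\Delta v=\mu+\varrho(\cdot,\nabla w)-\varrho(\cdot,\nabla w_{q_0})+O(\eps^3).
\]
On $\mathcal A$, the norms of both gradients lie in $[a/6,6a]$. By \eqref{rholip}, the right-hand side is thus a measure of total variation at most $C(\sigma+\eps^2\tau)\le C\sigma$. Moreover $\Delta_0v-\sqrt{|g|}\,\Delta v$ is the divergence of a vector field whose $L^2$ norm is at most $C\eps^2\sqrt\sigma\le C\sigma$.

By lemma \ref{split}, there is a harmonic function $v'$ with $\|v-v'\|_{W^{1,1}(\mathcal A)}\le C\sigma$. It also satisfies \eqref{rad}, so lemma \ref{ann} provides $\beta$. The bound on $|\beta|$ follows from \eqref{v}.\epf

To conclude, set $q=q_0+\beta$. By lemma \ref{model} (i), on $\mathcal A'$ we have
\[
\partial w_q-\partial w_{q_0}=-\beta+O(\eps^2|\beta|)=-\beta+O(\sigma).
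\]
With Claim 2, this gives $\|\partial w-\partial w_q\|_{L^1(\mathcal A')}\le C\sigma$. If $\sigma_0$ is small, then $|\beta|\le a/20$. In that case $\mathcal A'$ contains the annulus in \eqref{loc2}, and \eqref{loc1} follows from Claim 1. Proposition \ref{local} is proved.\epf

\section{Proof of theorem \ref{main}}\label{s5}

We use the balancing formula twice. A dilation bounds the deficit, and then a translation locates $\Sigma$. Let $r=\operatorname{dist}(\cdot,p)$ and $r_i=r(q_i)$. Since $d\le R$ and $\eps\le2\delta$, we have $r\le C\delta/\eps$ on all the balls $B(z,4)$ with $z\in\Omega$.

\begin{prop}\label{virial}
We have
\begin{equation}\label{V}
nm\Big(D-\sum_iD_i\Big)=b\sum_i\langle\nabla\Scal,r\nabla r\rangle(q_i)+O\Big(\delta^2D+\eps^5\sum_i(1+r_i^2)\Big).
\end{equation}
Consequently $N\ge1$ and
\begin{equation}\label{Dbound}
D\le C\eps^2\delta N .
\end{equation}
\end{prop}

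\pf{proposition \ref{virial}} Let $X=r\nabla r$ and $h=g-\nabla X$. The tensor $h$ is smooth and vanishes to second order at $p$. After rescaling, this gives $|h|\le C\eps^2r^2$ and $|\nabla h|\le C\eps^2r$. Hence
\[
\|h\|\le C\delta^2,\qquad\|h\|_{q_i}\le C\eps^2(1+r_i^2).
\]
By \eqref{bal}, $T(g)-T(h)=0$. So \eqref{B} and \eqref{C} give
\[
0=nm\Big(D-\sum_iD_i\Big)+\sum_iT_i(\nabla X)+O\Big(\delta^2D+\eps^5\sum_i(1+r_i^2)\Big).
\]
By lemma \ref{force}, $T_i(\nabla X)=-b\langle\nabla\Scal,X\rangle(q_i)+O(\eps^5(1+r_i))$. This proves \eqref{V}.

Now $D_i=O(\eps^4)$, $|\nabla\Scal|\le C\eps^3$ and $r_i\le C\delta/\eps$. Absorbing the term $\delta^2D$ in the left-hand side of \eqref{V}, we obtain \eqref{Dbound}. If $N$ were $0$, then $D$ would be $0$, and \eqref{A} with $\Phi=1$ would give $|\Sigma|=0$.\epf

We now take $\delta$ to be the original diameter of $\Sigma$, and $p=p_\Sigma$. The centre of mass lies in every small closed ball containing $\Sigma$; see \cite{Ka}. Thus $\Sigma$ lies within original distance $\delta$ of $p$, as required in section \ref{s1}.

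Let $e\in T_pM$ be a unit vector. Extend it to a vector field $X$ by parallel transport along the geodesics issuing from $p$. Then $\nabla X(p)=0$, and
\[
|X|=1,\qquad|\nabla X|\le C\eps^2r,\qquad|\nabla^2X|\le C\eps^2 .
\]
In particular $\|\nabla X\|\le C\eps\delta$. By \eqref{bal}, \eqref{B} and \eqref{Dbound},
\[
\Big|\sum_iT_i(\nabla X)\Big|\le C\eps\delta\,(\eps^2\delta+\eps^3)N\le C\eps^3\delta^2N .
\]
Lemma \ref{force} turns this into
\begin{equation}\label{avg}
\Big|\frac1N\sum_i\langle\nabla\Scal,X\rangle(q_i)\Big|\le C\eps^3\delta^2 .
\end{equation}

Let $x^1,\dots,x^m$ be normal coordinates at $p$. By the choice of $p$, we have $\int_\Sigma x^\alpha=0$. We also have $\|x^\alpha\|\le C\delta/\eps$ and $|\nabla^2x^\alpha|\le C\eps\delta$. Hence
\[
\int_{S_i}x^\alpha=|\Sn|\,x^\alpha(q_i)+O(\eps\delta).
\]
Applying \eqref{A} to $\Phi=x^\alpha$ and using \eqref{Dbound}, we find $\big|\frac1N\sum_ix^\alpha(q_i)\big|\le C\eps\delta$. Taylor's formula along the geodesic from $p$ to $q_i$ reads
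\[
\langle\nabla\Scal,X\rangle(q_i)=\langle\nabla\Scal(p),e\rangle+\nabla^2\Scal(p)(\exp_p^{-1}q_i,e)+O(\eps^5r_i^2).
\]
The average of the second term is $O(\eps^5\delta)$, and the third term is $O(\eps^3\delta^2)$. So \eqref{avg} gives $|\nabla\Scal(p)|\le C\eps^3\delta^2$.

In the original metric, this is the estimate $|\nabla\Scal(p_\Sigma)|\le C\delta^2$. The estimate on $\Sigma$ follows, because $\nabla\Scal$ is Lipschitz.\hfill$\blacksquare$

\section{Proof of theorem \ref{rigid}}\label{s6}

Let $p$ be a nondegenerate local maximum of $\Scal$. Let $\mathcal H<0$ be the Hessian of the original scalar curvature at $p$, written in a fixed orthonormal frame. In this section, constants may also depend on $\mathcal H$.

Assume that the theorem is false. Then there is a sequence of closed connected embedded CMC hypersurfaces $\Sigma\subset B(p,\delta)$, with $\delta\to0$, none of which is a leaf of Ye's foliation. We omit the index of the sequence, we rescale as in section \ref{s1}, and we use normal coordinates at $p$. Taylor's formula gives
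\begin{equation}\label{hess}
\langle\nabla\Scal,r\nabla r\rangle(q_i)=\eps^4\mathcal H(q_i,q_i)+O(\eps^5r_i^3),
\end{equation}
and this is at most $-c\eps^4r_i^2$ because $\eps r_i\le C\delta$.

\medskip
\noindent{\bf Claim 1:} {\it We have $N\le C$, $r_i\le C$ for all $i$, and $D\le C\eps^4$.}

\pf{Claim 1} By \eqref{V} and \eqref{hess},
\[
D+\eps^4\sum_ir_i^2\le C\eps^4N .
\]
So at least half of the points $q_i$ lie in a ball of fixed radius. Their mutual distances are at least $10a$, hence $N\le C$. The other two bounds follow.\epf

After passing to a subsequence, $N\ge1$ is constant and $q_i\to\bar q_i\in\R^m$, where the points $\bar q_i$ are distinct. By \eqref{A}, $\Sigma$ converges as an oriented varifold to the sum of the unit spheres $\bar S_i$ centred at the $\bar q_i$.

We use Allard's theorem \cite{Al} in the following form. Suppose that hypersurfaces with uniformly bounded mean curvature converge as varifolds, in an open set, to a smooth hypersurface with multiplicity one. Then they are locally graphs over it, converging in $C^{1,1/2}$. By Schauder estimates \cite{GT}, our sequence therefore converges smoothly, with multiplicity one, near every point which lies on only one of the spheres $\bar S_i$.

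\medskip
\noindent{\bf Claim 2:} {\it We have $\liminf\eps^{-4}\big(D-\sum_iD_i\big)\ge0$.}

\pf{Claim 2} For each $i$, fix a compact set $\Gamma_i\subset\bar S_i$ which does not meet the other spheres. We identify it with a subset of $\Sn$. Near $\Gamma_i$, the hypersurface $\Sigma$ is a radial graph
\[
\xi\mapsto\exp_{q_i}\big((1+f_{q_i}(\xi)+u(\xi))\xi\big),
\]
with the outward orientation, and $u\to0$ smoothly. Let $\phi\ge0$ be a cut-off function which equals $1$ near $\Gamma_i$ and is supported away from the other spheres. The function $\Phi=\phi\operatorname{dist}(\cdot,S_i)$ vanishes on all the bubbles. So \eqref{A} and Claim 1 show that the $L^1$ norm of $u$ on a neighbourhood of $\Gamma_i$ is at most $C_\Gamma\eps^3$. Here $C_\Gamma$ may depend on the sets $\Gamma_i$.

The mean curvatures of $\Sigma$ and $S_i$ differ by $\langle\ell_{q_i},\xi\rangle$. Thus $u$ solves a uniformly elliptic linear equation whose coefficients are bounded in $C^1$ and whose right-hand side is $O(\eps^3)$ in $C^1$. Interior estimates give
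\[
\|u\|_{C^2(\Gamma_i)}\le C_\Gamma\eps^3 .
\]
In particular, the shape operator of $\Sigma$ above $\Gamma_i$ satisfies $A-I=O(\eps^2)$ far enough in the sequence. Moreover, the values of $\Psi$ at corresponding points of $\Sigma$ and $S_i$ differ by at most $C_\Gamma\eps^5$.

Take a point of $\Sigma$ above $\Gamma_i$. For $t\le1-C\eps^2$, both $y$ and $\det Y$ are positive, so $J\le\det Y$. For $1-C\eps^2\le t\le1$, both $y^n$ and $\det Y$ are $O(\eps^{2n})$. Using $y_+^n-J\ge0$, then \eqref{Q} and $\tr A=n$, we get
\[
\int_0^2(y_+^n-J)\,dt\ge\int_0^1(y^n-\det Y)\,dt-C\eps^6=\Psi-C\eps^6 .
\]
We integrate this over the parts of $\Sigma$ above the sets $\Gamma_i$, which are disjoint. Since $|\Psi|\le C\eps^4$ on the bubbles, we obtain
\[
D\ge\sum_iD_i-C\eps^4\sum_i|\bar S_i\setminus\Gamma_i|-C_\Gamma\eps^5,
\]
where $C$ does not depend on the $\Gamma_i$. Two distinct spheres meet in a set of zero area. So $|\bar S_i\setminus\Gamma_i|$ can be made arbitrarily small, and the claim follows.\epf

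We now divide \eqref{V} by $\eps^4$ and pass to the limit. By \eqref{hess} and the two claims,
\[
\sum_i\mathcal H(\bar q_i,\bar q_i)\ge0 .
\]
Hence every $\bar q_i$ is $0$. These points are distinct, so $N=1$.

By the monotonicity formula \cite{Al}, $\Sigma$ converges to the unit sphere in the Hausdorff distance. By Allard's theorem, the convergence is smooth and of multiplicity one. For $q$ near $0$, we can thus write $\Sigma=\{\exp_q((1+f^q(\xi))\xi)\}$. The map $q\mapsto\int_{\Sn}f^q(\xi)\,\xi\,d\xi$ converges in $C^1$ to the corresponding map for the Euclidean unit sphere, whose differential at $0$ is $-\frac{|\Sn|}{m}I$. So it vanishes at some $q=o(1)$. The uniqueness in lemma \ref{ye} then gives $\Sigma=S_q$ and $\ell_q=0$. By the last part of that lemma, $\Sigma$ is a leaf of Ye's foliation, which is a contradiction.\hfill$\blacksquare$

\medskip
\noindent{\bf Remark.} Formula \eqref{V} says that any deficit in excess of that of the bubbles must be paid for by a scalar curvature which increases away from $p$. This sign agrees with Brendle's theorem. In the arXiv version of \cite{BM}, the finite chains are stated to be centred at a maximum of the scalar curvature along the axis. Those maxima are degenerate in $M$, so theorem \ref{rigid} does not apply to them, but \eqref{V} points to the opposite sign. No result of \cite{BM} is used in our proofs.

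\appendix

\section{Construction of the bubbles}\label{aA}

\pf{lemma \ref{ye}} We follow \cite{Ye,PX}. Fix an orthonormal frame at $q$, and let $g_{ij}$ be the original metric in the associated normal coordinates. The rescaled metric is $g_{ij}(\eps x)$. It depends smoothly on the frame and on $\eps$, including zero and negative values of $\eps$, and it equals $\delta_{ij}+O(\eps^2)$.

Let $H_\eps(f)$ be the mean curvature of the radial graph of $1+f$. We must solve $H_\eps(f)-n-\langle\ell,\xi\rangle=0$, with $f$ orthogonal to the linear functions. At $\eps=0$ and $(f,\ell)=0$, the linearization is
\[
(f,\ell)\mapsto-(\Delta_{\Sn}+n)f-\langle\ell,\xi\rangle .
\]
It is an isomorphism onto $C^{k,1/2}$ when $f$ ranges over $C^{k+2,1/2}$ with this orthogonality condition. The implicit function theorem gives a unique small solution. It depends smoothly on $\eps$ and on the frame, and it is $O(\eps^2)$. The map $x\mapsto-x$ exchanges the metrics with parameters $\eps$ and $-\eps$, so $\ell$ is odd in $\eps$.

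In terms of the curvature of the rescaled metric at $q$,
\[
\sqrt{|g|}=1-\tfrac16\Ric(x,x)-\tfrac1{12}(\nabla_x\Ric)(x,x)+O(\eps^4).
\]
Since $H_\eps(0)=n+\partial_r\log\sqrt{|g|}$ at $r=1$, we obtain
\[
\langle\ell,\xi\rangle=-\tfrac13\Ric(\xi,\xi)-\tfrac14(\nabla_\xi\Ric)(\xi,\xi)-(\Delta_{\Sn}+n)f+O(\eps^4).
\]
We multiply by $\xi$ and integrate over $\Sn$. The first and third terms on the right-hand side disappear. We then use
\[
\int_{\Sn}\xi^i\xi^j\xi^k\xi^l=\frac{|\Sn|}{m(m+2)}(\delta^{ij}\delta^{kl}+\delta^{ik}\delta^{jl}+\delta^{il}\delta^{jk})
\]
and the identity $2\operatorname{div}\Ric=\nabla\Scal$. This gives $\ell=-\nabla\Scal/(2(m+2))+O(\eps^4)$. By parity, the error is $O(\eps^5)$.

Finally, $\eps^{-3}\ell$ is smooth in $\eps$ and in the frame. At $\eps=0$ it is a nonzero multiple of the gradient of the original scalar curvature. The implicit function theorem gives its unique zero near a nondegenerate critical point, and this is how the leaves are defined in \cite{Ye}.\epf

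\section{Two lemmas on harmonic functions}\label{aB}

\begin{lemma}\label{split}
Let $U\subset\R^m$ be a ball or an annulus. Let $v\in H^1(U)$ satisfy $\Delta_0v=\lambda+\Xi$, where $\lambda$ is a finite measure and $\Xi\in H^{-1}(U)$. Then $v=v'+u_1+u_2$, where $v'$ is harmonic and
\[
\|u_1\|_{W^{1,1}(U)}\le C_U|\lambda|(U),\qquad\|u_2\|_{H^1(U)}\le C_U\|\Xi\|_{H^{-1}(U)} .
\]
\end{lemma}

\pf{lemma \ref{split}} Let $u_1$ be the convolution of $\lambda$ with the fundamental solution, which belongs to $W^{1,1}_{loc}$. Let $u_2\in H^1_0(U)$ solve $\Delta_0u_2=\Xi$. The remainder is harmonic by Weyl's lemma.\epf

\begin{lemma}\label{ann}
Let $v$ be harmonic on $\mathcal A=\{a/4<|x|<4a\}$, and assume that $\|x\cdot\partial v-v\|_{L^1(\mathcal A)}\le\sigma$. Then there is $\beta\in\R^m$ such that $\|v+\beta\cdot x\|_{C^1(\mathcal A')}\le C\sigma$, where $\mathcal A'=\{a/3<|x|<3a\}$.
\end{lemma}

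\pf{lemma \ref{ann}} The function $\Lambda=x\cdot\partial v-v$ is harmonic, so $\|\Lambda\|_{C^2(\mathcal A')}\le C\sigma$. In polar coordinates $(r,\xi)$, we have $r\partial_rv=v+\Lambda$ and $r\partial_r^2v=\partial_r\Lambda$. The equation $\Delta_0v=0$ thus becomes
\[
(\Delta_{\Sn}+n)v=-r\partial_r\Lambda-n\Lambda .
\]
The kernel of $\Delta_{\Sn}+n$ consists of the linear functions. So there is $\beta$ such that $v+\beta\cdot x$ is $O(\sigma)$ in $C^1$ on the sphere $r=a$. Integrating $\partial_r(v/r)=\Lambda/r^2$ extends this bound to $\mathcal A'$.\epf

\begin{thebibliography}{99}
\bibitem{Al} W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972), 417--491.
\bibitem{Br} S. Brendle, Constant mean curvature surfaces in warped product manifolds, Publ. Math. IH\'ES 117 (2013), 247--269.
\bibitem{BM} A. Butscher and R. Mazzeo, CMC hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 11 (2012), 653--706; arXiv:0812.3133.
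\bibitem{CM} G. Ciraolo and F. Maggi, On the shape of compact hypersurfaces with almost-constant mean curvature, Comm. Pure Appl. Math. 70 (2017), 665--716.
\bibitem{DM} M. G. Delgadino and F. Maggi, Alexandrov's theorem revisited, Anal. PDE 12 (2019), 1613--1642.
\bibitem{Dr} O. Druet, Sharp local isoperimetric inequalities involving the scalar curvature, Proc. Amer. Math. Soc. 130 (2002), 2351--2361.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic partial differential equations of second order, Springer, 2001.
\bibitem{HK} E. Heintze and H. Karcher, A general comparison theorem with applications to volume estimates for submanifolds, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 451--470.
\bibitem{JN} V. Julin and J. Niinikoski, Quantitative Alexandrov theorem and asymptotic behavior of the volume preserving mean curvature flow, Anal. PDE 16 (2023), 679--710.
\bibitem{Ka} H. Karcher, Riemannian center of mass and mollifier smoothing, Comm. Pure Appl. Math. 30 (1977), 509--541.
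\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, The structure of complete embedded surfaces with constant mean curvature, J. Differential Geom. 30 (1989), 465--503.
\bibitem{La} P. Laurain, Concentration of CMC surfaces in a 3-manifold, arXiv:2211.11813.
\bibitem{MP} R. Mazzeo and F. Pacard, Foliations by constant mean curvature tubes, Comm. Anal. Geom. 13 (2005), 633--670.
\bibitem{MR} S. Montiel and A. Ros, Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures, in Differential geometry, Pitman Monogr. Surveys Pure Appl. Math. 52 (1991), 279--296.
\bibitem{Pa} F. Pacard, Constant mean curvature hypersurfaces in Riemannian manifolds, Riv. Mat. Univ. Parma (7) 4* (2005), 141--162.
\bibitem{PX} F. Pacard and X. Xu, Constant mean curvature spheres in Riemannian manifolds, Manuscripta Math. 128 (2009), 275--295.
\bibitem{Su} T. Sun, A note on constant geodesic curvature curves on surfaces, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1569--1584.
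\bibitem{Wei} H. F. Weinberger, Remark on the preceding paper of Serrin, Arch. Rational Mech. Anal. 43 (1971), 319--320.
\bibitem{Wen} H. C. Wente, Counterexample to a conjecture of H. Hopf, Pacific J. Math. 121 (1986), 193--243.
\bibitem{Ye} R. Ye, Foliation by constant mean curvature spheres, Pacific J. Math. 147 (1991), 381--396.
\end{thebibliography}

\end{document}
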